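\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Rp}{\mathcal{R}^+}
\newcommand{\s}{\mathfrak{s}}

\begin{document}

\title[A gluing formula and positive scalar curvature]{A $K$-theoretic gluing formula and spaces of positive scalar curvature metrics on $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

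\begin{abstract}
We prove that the spaces of positive scalar curvature metrics on $\CP^2$ and $S^2 \times S^2$ are not contractible. They have non-zero mod $2$ homology and non-trivial homotopy groups in infinitely many degrees. The same holds for every connected sum of copies of $\CP^2$, $\CPb$ and $S^2\times S^2$ which is spin or has non-zero signature, and for every rational or ruled surface other than the non-trivial sphere bundles. The proof uses a $K$-theoretic version of the Baraglia-Konno gluing formula for families twisted by charge conjugation, applied to an involution of $S^4$ found by Kang, Park and Taniguchi. Further applications concern positive sectional and Ricci curvature, and exotic smooth bundles with fibre $\CP^2$ or $S^2 \times S^2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Rp(X)$ denote the space of metrics of positive scalar curvature on a closed oriented manifold $X$, with the $\mathcal{C}^\infty$ topology, and suppose that it is non-empty. This space is contractible when $X$ has dimension $2$ \cite{rost} or $3$ \cite{bakl}. When $X$ is spin and has dimension at least $5$, it has non-trivial homotopy groups in infinitely many degrees, by work of Botvinnik, Ebert and Randal-Williams \cite{berw} and Perlmutter \cite{per}. One would like to know which of these two behaviours occurs in dimension $4$.

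Ruberman \cite{rub} used $1$-parameter Seiberg-Witten invariants to find simply-connected $4$-manifolds for which $\Rp(X)$ is disconnected. Higher homotopy groups were detected by Konno \cite{kon} and Auckly-Ruberman \cite{auru}. These arguments split $X$ as a connected sum in which one summand has a non-zero Seiberg-Witten invariant and the other has $b^+>0$. They therefore say nothing when $X$ is a rational surface or is definite, and on a given manifold they reach only finitely many degrees. Recently Kang, Park and Taniguchi \cite{kpt} proved that $\Rp(S^4)$ is disconnected and has non-trivial homotopy groups in infinitely many degrees. Their results on $\Rp(X)$ concern $\Z_2$-homology spheres. As far as we know, it has remained open whether $\Rp(\CP^2)$ or $\Rp(S^2\times S^2)$ is contractible.

In this paper we settle this question. Write $\Sigma_g$ for the closed oriented surface of genus $g \ge 0$.

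\begin{theorem}\label{thm:main}
Let $X$ be a connected sum of finitely many manifolds, each of which is $\CPb$, $S^1 \times S^3$ or $S^2 \times \Sigma_g$ for some $g \ge 0$. Then $\Rp(X)$ has a path component $\mathcal{C}_0$ with the following properties for every $m \ge 1$:
\begin{itemize}
\item[(1)]{$H_j(\mathcal{C}_0 , \Z_2) \neq 0$ for some $j$ with $m \le j < 2^{m+b^+(X)+3}$.}
\item[(2)]{$\pi_j(\mathcal{C}_0) \neq 0$ for some $j$ with $m \le j \le 2m+2b^+(X)+5$.}
\end{itemize}
In particular, $\Rp(X)$ is not homotopy equivalent to a finite-dimensional complex.
\end{theorem}

The space $\Rp(X)$ does not depend on the orientation of $X$, and $(S^2 \times S^2) \# \CPb$ is diffeomorphic to $\CP^2 \#^2 \CPb$. So the theorem covers $\CP^2$, $\#^k (S^2\times S^2)$, $\#^p \CP^2 \#^q \CPb$ for $p \neq q$, and all rational and ruled surfaces except the non-trivial $S^2$-bundles.

Let us describe the idea of the proof, which comes from the gluing formula of Baraglia and Konno \cite{bk}. An involution of a $4$-manifold which takes a Spin$^c$-structure to its conjugate defines a family over $\RP^\infty$, and the Seiberg-Witten equations of this family can be twisted by charge conjugation. It is shown in \cite{bk} that an equivariant connected sum with a suitable manifold $N$ multiplies the resulting invariant by the mod $2$ Euler class of $H^+(N) \otimes \R_-$, where $\R_-$ is the sign representation. If the involution acts trivially on $H^+(N)$, this class is a power of the generator of $H^*(\RP^\infty,\Z_2)$. Thus the invariant survives, although the ordinary Seiberg-Witten invariants of the sum vanish.

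In \cite{bk} the other summand $M$ has $b^+(M)>1$. We wish to take $M = S^4$, so that the connected sum is $N$ itself, and for this we replace cohomology by $K$-theory. To an \emph{admissible triple} $(X , \iota , \s)$, consisting of a $4$-manifold, an involution and a Real Spin$^c$-structure (Definition \ref{def:adm}), we attach an element
\[
SW^K(X , \iota , \s) \in R(\Z_2) = \Z[\xi]/(\xi^2-1), \qquad \xi = \R_- \otimes \C.
\]
It has the following two properties.

\begin{theorem}\label{thm:props}
The following hold for admissible triples.
\begin{itemize}
\item[(1)]{Let $B$ be a compact $\Z_2$-space which admits an equivariant map to $\Rp(X)$. Then the image of $SW^K(X,\iota,\s)$ in $K_{\Z_2}(B)$ is $(1-\xi)^{b^+(X)}$.}
\item[(2)]{If $N$ has an invariant metric of positive scalar curvature, then
\[
SW^K(M \# N) = SW^K(M) \cdot (1-\xi)^{b^+(N)}.
\]}
\end{itemize}
\end{theorem}

The factor in (2) is the $K$-theoretic Euler class of $H^+(N) \otimes \xi$. We apply (2) to the involution of $S^4$ constructed in \cite{kpt}, and use (1) to bound from above the size of the equivariant families in $\Rp(X)$. A doubling construction gives lower bounds, and these force $\Rp(X)$ to have homology and homotopy in high degrees.

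In Section \ref{sec:appl} we give two further applications.

\begin{corollary}\label{cor:curv}
Conclusions (1) and (2) of Theorem \ref{thm:main} hold for the component of the Fubini-Study metric in the space of metrics of positive sectional curvature on $\CP^2$. They also hold for the components of the standard metrics in the spaces of metrics of positive Ricci curvature on $\CP^2$ and $S^2 \times S^2$.
\end{corollary}

\begin{theorem}\label{thm:bundles}
Let $X$ be as in Theorem \ref{thm:main}. There are two smooth $X$-bundles over $\RP^{2b^+(X)+6}$ which are isomorphic as topological bundles, and of which exactly one admits a fibrewise metric of positive scalar curvature. In particular, they are not smoothly isomorphic.
\end{theorem}

Thus there are exotic $\CP^2$-bundles over $\RP^6$ and exotic $(S^2\times S^2)$-bundles over $\RP^8$. That the diffeomorphism and homeomorphism groups of these manifolds are not weakly equivalent was shown by other methods in \cite{lixi}. It is asked in \cite{kpt} whether the two manifolds admit exotic diffeomorphisms. We do not answer that question, nor do we decide whether $\Rp(\CP^2)$ and $\Rp(S^2\times S^2)$ are connected.

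Besides standard Seiberg-Witten theory, we rely on two quoted results: the connected sum formula for Miyazawa's Real degree \cite{miy,bar} and the example of \cite{kpt}. They are stated as Theorems \ref{thm:mult} and \ref{thm:kpt}. The case $X=S^4$ of Theorem \ref{thm:main} (2), without the bounds on $j$, is in \cite{kpt}. That paper also shows that the Real degree controls an invariant of the mapping torus of an involution of a homology sphere, which is the closest precedent for our use of it. Taking the $K$-theoretic degree of the monopole map goes back to Furuta \cite{fur}, and was carried out for Real structures by Kato \cite{kato}.

The paper is organised as follows. Section \ref{sec:inv} defines $SW^K$ and expresses it in terms of the Real degree. Sections \ref{sec:psc} and \ref{sec:glue} prove the two parts of Theorem \ref{thm:props}. Section \ref{sec:ball} contains the doubling construction, and Section \ref{sec:appl} the proofs of the remaining results.

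\section{The $K$-theoretic Seiberg-Witten invariant of an involution}\label{sec:inv}

\subsection{Admissible triples}

Let $X$ be a closed, connected, oriented, smooth $4$-manifold with an orientation preserving smooth involution $\iota$ and an invariant metric. A \emph{Real structure} on a Spin$^c$-structure $\s$ is an antilinear isometric lift $I$ of $\iota$ to the spinor bundles $S^\pm$ which respects Clifford multiplication and satisfies $I^2=1$. It acts on Spin$^c$-connections, and we let it act on imaginary valued forms by $-\iota^*$. The Seiberg-Witten equations are equivariant for this action.

\begin{definition}\label{def:adm}
Let $\s$ be a Spin$^c$-structure equipped with a Real structure. The triple $(X,\iota,\s)$ is \emph{admissible} if:
\begin{itemize}
\item[(i)]{the fixed point set of $\iota$ has a $2$-dimensional component,}
\item[(ii)]{$c_1(\s)^2 = \sigma(X)$, so that the Dirac operator has index zero,}
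\item[(iii)]{$\iota$ acts trivially on $H^1(X,\R)$ and on $H^+(X)$.}
\end{itemize}
\end{definition}

\begin{example}\label{ex:spin}
Suppose that $X$ is spin with $\sigma(X)=0$, and that $\iota$ preserves the spin structure and satisfies (i) and (iii). Near a fixed surface $\iota$ is a rotation by $\pi$, so a lift $\tilde\iota$ to the spinor bundles has square $-1$. If $j$ is the quaternionic structure, then $I = j\tilde\iota$ is a Real structure and the triple is admissible. This applies to $S^2\times \Sigma_g$ and $S^1\times S^3$, with $\iota$ a rotation by $\pi$ of the factor $S^2$ or $S^3$. In both cases there is an invariant product metric of positive scalar curvature.
\end{example}

\begin{example}\label{ex:cp2}
Complex conjugation on $\CP^2$ lifts to a Real structure on the Spin$^c$-structure with spinor bundle $\wedge^{0,*} \otimes \mathcal{O}(-1)$, whose first Chern class generates $H^2(\CP^2,\Z)$. Reversing the orientation gives an admissible triple on $\CPb$. The Fubini-Study metric is invariant.
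\end{example}

\subsection{The degree of a Fredholm family}\label{sec:deg}

Let $B$ be a compact Hausdorff $\Z_2$-space and let $V,W$ be real Hilbert spaces with orthogonal involutions. Let $D \subset V$ be a closed ball about the origin. Consider an equivariant map
\[
\mu : B \times D \to W, \qquad \mu_t = l_t + k_t,
\]
where $l_t$ is an equivariant norm continuous family of linear Fredholm maps, $k$ is continuous with relatively compact image, and $\mu$ has no zeros on $B \times \partial D$. Such a map is proper, so $\|\mu\| \ge \delta$ on $B \times \partial D$ for some $\delta>0$.

Choose a finite-dimensional invariant subspace $W' \subset W$, with orthogonal projection $p$, such that $W' + \operatorname{im}(l_t) = W$ for all $t$ and $\|k - pk\|<\delta$. Then $V' = l^{-1}(W')$ is an equivariant vector bundle on $B$, and $F = l+pk$ is a map of pairs
\[
F : (D(V') , S(V')) \to (W' , W' \setminus 0).
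\]
The fibrewise product $F \times F$ is a map of the same kind from $V' \otimes \C$ to $W' \otimes \C$. Writing $\tau$ for the Thom class in equivariant $K$-theory, we define $\deg_K(\mu) \in K_{\Z_2}(B)$ by
\[
(F\times F)^* \tau_{W' \otimes \C} = \deg_K(\mu) \cdot \tau_{V' \otimes \C}.
\]
Enlarging $W'$ changes $F$, up to homotopy, by taking its product with a linear isomorphism of bundles \cite[\textsection 2]{bf}, \cite[\textsection 2]{bk2}. The complexification of such an isomorphism preserves Thom classes. Hence $\deg_K(\mu)$ does not depend on $W'$. It is natural in $B$, and by using the base $B \times [0,1]$ we see that it is invariant under homotopies without zeros on $\partial D$. It is unchanged if $D$ is replaced by a smaller ball containing all the zeros in its interior.

\subsection{The monopole map}

Let $(X,\iota,\s)$ be admissible. Fix an invariant metric $g_*$ and an $I$-invariant connection $A_*$ on the determinant line bundle. Let $\mathcal{R}(X)$ be the space of all metrics. For $g \in \mathcal{R}(X)$ there is a unique positive $g_*$-symmetric automorphism of $TX$ which takes $g_*$ to $g$. We use it to regard $S^\pm$ as the spinor bundles of $g$. This identification is natural with respect to $\iota$.

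Let $\mathcal{A}$ be the space of imaginary $1$-forms of class $L^2_4$ which are co-exact for $g_*$, and let $H$ be the space of imaginary self-dual harmonic forms for $g_*$. Since $\mathcal{A}$ is a complement to the closed forms, every imaginary $g$-self-dual form $\eta$ of class $L^2_3$ can be written uniquely as
\[
\eta = d^{+_g} (G_g \eta) + \eta_0,
\]
where $G_g\eta \in \mathcal{A}$ and $\eta_0$ is $g$-harmonic. Let $P_g\eta \in H$ be the self-dual part, with respect to $g_*$, of the cohomology class of $\eta_0$. The map $\eta_0 \mapsto P_g \eta_0$ is an isomorphism from the imaginary $g$-self-dual harmonic forms to $H$. Put
\[
A_g = A_* - G_g(F_{A_*}^{+_g}), \qquad s_g = P_g(F_{A_*}^{+_g}).
\]
Thus $F_{A_g}^{+_g}$ is harmonic, and it vanishes precisely when $s_g=0$. Set
\[
V = L^2_4(S^+) \oplus \mathcal{A}, \qquad W = L^2_3(S^-) \oplus \mathcal{A} \oplus H,
\]
and define $\mu_g : V \to W$ by
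\[
\mu_g(\psi , a) = \bigl( D_{g,A_g+a}\psi , \; a - G_g q(\psi) , \; s_g - P_g q(\psi) \bigr),
\]
where $q$ is the quadratic term of the Seiberg-Witten equations. We have
\begin{equation}\label{equ:split}
\mu_g = l_g + c_g + s_g, \qquad l_g(\psi,a) = (D_{g,A_g}\psi , a , 0),
\end{equation}
where $c_g$ is quadratic and compact. These maps depend continuously on $g$ and satisfy $\mu_{\iota^*g} = I \mu_g I$.

The zeros of $\mu_g$ are the solutions of the unperturbed Seiberg-Witten equations for $g$ whose connection lies in $A_* + \mathcal{A}$. By the usual a priori estimates they are uniformly bounded as $g$ ranges over a compact set. So any equivariant map $\gamma : B \to \mathcal{R}(X)$ gives a family $\mu_\gamma$ to which \textsection\ref{sec:deg} applies, on any sufficiently large ball.

\begin{definition}
We set $SW^K(X,\iota,\s) = \deg_K(\mu_{g_*}) \in R(\Z_2)$, taking $B$ to be a point.
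\end{definition}

\begin{lemma}\label{lem:pullback}
For any equivariant map $\gamma : B \to \mathcal{R}(X)$, the class $\deg_K(\mu_\gamma)$ is the image of $SW^K(X,\iota,\s)$ in $K_{\Z_2}(B)$.
\end{lemma}
\begin{proof}
The metrics $(1-\lambda)\gamma + \lambda g_*$ form an equivariant homotopy from $\gamma$ to the constant map.
\end{proof}

\subsection{Relation to the Real degree}

Write $b = b^+(X)$. The Dirac operator of $(g_*,A_{g_*})$ commutes with $I$, and multiplication by $i$ exchanges the two eigenspaces of $I$. So by (ii) it has index zero on each eigenspace. By (iii), $I$ acts as $-1$ on $H$. Therefore a finite-dimensional approximation $F$ of $\mu_{g_*}$ has
\begin{equation}\label{equ:reps}
V' \cong \R^{n} \oplus \R_-^{n'}, \qquad W' \cong \R^{n} \oplus \R_-^{n'+b}
\end{equation}
for some $n,n'$. By (iii) there are no non-zero $I$-invariant imaginary harmonic $1$-forms. Hence the restriction $F^I$ to the fixed subspaces represents the Real Bauer-Furuta invariant. The absolute value of its degree is Miyazawa's invariant \cite{miy,bar}. We call it the \emph{Real degree} and denote it by $d(X,\iota,\s)$.

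\begin{proposition}\label{prop:char}
Let $d = d(X,\iota,\s)$. Then
\[
SW^K(X,\iota,\s) = (1-\xi)^b + 2^{b-1}(d^2-1)(1-\xi).
\]
\end{proposition}
\begin{proof}
Write $\kappa = SW^K(X,\iota,\s)$. It is enough to show that the character of $\kappa$ takes the value $2^bd^2$ at $I$, and that at the identity it takes the value $1$ if $b=0$ and $0$ if $b>0$.

Restrict the equation defining $\kappa$ to the fixed subspaces. The map $F^I \times F^I$ has degree $d^2$ and the Euler class of $\xi$ is $1-\xi$, so \eqref{equ:reps} gives
\[
d^2 (1-\xi)^{n'+b} = \kappa \, (1-\xi)^{n'}.
\]
Evaluating at $I$ gives $\kappa(I) = 2^b d^2$.

If $b>0$, then $F$ maps to a sphere of larger dimension and $\kappa(1)=0$. If $b=0$, choose $W'$ to be invariant under the circle of constant gauge transformations as well. Then $V'$ and $W'$ are isomorphic representations of $S^1$, and $F$ is equivariant and restricts to the identity on the $S^1$-fixed subspaces. The same restriction argument, now in the integral domain $R(S^1)$, shows that the $S^1$-equivariant degree is $1$. Hence $\kappa(1)=1$.
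\end{proof}

\section{Families with positive scalar curvature}\label{sec:psc}

In this section we prove part (1) of Theorem \ref{thm:props}. The individual metrics of the family need not be invariant. So when $c_1(\s) \neq 0$, reducible solutions exist only over part of $B$, and the Dirac operator need not be invertible elsewhere.

\begin{proof}[Proof of Theorem \ref{thm:props} (1)]
Let $\gamma : B \to \Rp(X)$ be equivariant. Write \eqref{equ:split} over $t \in B$ as $\mu_t = l_t + c_t + s_t$, and let $D_t$ be the Dirac operator occurring in $l_t$. By Lemma \ref{lem:pullback} we must show that $\deg_K(\mu) = (1-\xi)^b$.

Since the scalar curvature is positive, the Weitzenb\"ock formula shows that every zero of $\mu_t$ has $\psi=0$. Thus the only zero is the origin, and it occurs only when $s_t=0$. We may therefore work on the unit ball of $V$. When $s_t=0$, the connection defining $D_t$ has anti-self-dual curvature. The Weitzenb\"ock formula then shows that $D_t$ is injective, hence invertible since its index is zero. By compactness there are $r,\delta>0$ such that, over $U = \{ t : |s_t| \le r\}$, the operator $D_t$ is invertible and $\|l_tv\| \ge \delta\|v\|$ for all $v \in V$.

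We first deform $\mu$ to an affine map. Fix a small $\epsilon>0$. For $\lambda \in [\epsilon,1]$ the maps
\[
\lambda^{-1}\mu_t(\lambda v) = l_tv + \lambda c_t(v) + \lambda^{-1}s_t
\]
have no zeros with $\|v\|=1$. Next consider
\[
l_tv + \theta c_t(v) + \epsilon^{-1}s_t, \qquad \theta \in [0,\epsilon].
\]
Suppose this vanishes at some $(t,v)$ with $\|v\|=1$, and let $C$ be a bound for $c$ on the unit ball. The component in $H$ gives $|s_t| \le C\epsilon^2$, and the other components give $\|l_tv\| \le C\epsilon$. This is impossible if $C\epsilon^2 \le r$ and $C\epsilon<\delta$. Hence $\deg_K(\mu) = \deg_K(l + \epsilon^{-1}s)$.

For the affine map we can take $W' = W'' \oplus 0 \oplus H$, where $W''$ is a finite-dimensional invariant space of spinors spanning all the cokernels of the $D_t$. Then $V'_t = D_t^{-1}(W'')$ and
\[
F(t,\psi) = (D_t\psi , \epsilon^{-1}s_t).
\]
Let $B' = \{t : |s_t| \ge r\}$. Since $F$ has no zeros over $B'$, the pullback of the Thom class lifts to $K$-theory relative to the part over $B'$. By excision this lift can be computed over $U$. There $D_t : V'_t \to W''$ is an isomorphism, so the lift is $y \cdot \tau_{V'\otimes\C}$, where
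\[
y = (s,s)^*\tau_{H \otimes \C} \in K_{\Z_2}(B,B').
\]
Thus $\deg_K(\mu)$ is the image of $y$ in $K_{\Z_2}(B)$. Deforming $s$ to zero shows that this is the Euler class of $H \otimes \C \cong \xi^{\oplus b}$, which is $(1-\xi)^b$.
\end{proof}

Combining this with Proposition \ref{prop:char}, we obtain:

\begin{corollary}\label{cor:relation}
Let $(X,\iota,\s)$ be admissible, with Real degree $d$ and $b^+(X)=b$. If there is an equivariant map $B \to \Rp(X)$, then
\[
2^{b-1}(d^2-1)(1-\xi) = 0 \quad \text{in } K_{\Z_2}(B).
\]
\end{corollary}

Taking $B$ to be a point recovers the known fact \cite{miy,bar} that $d=1$ if $X$ has an invariant metric of positive scalar curvature.

\section{The gluing formula}\label{sec:glue}

Given admissible triples on $M$ and $N$, form the equivariant connected sum at points of $2$-dimensional components of the fixed point sets. The Real Spin$^c$-structures glue to give an admissible triple on $M\# N$. We quote the following Real version of Bauer's connected sum theorem \cite{bau}.

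\begin{theorem}[\cite{miy,bar}]\label{thm:mult}
The Real degree satisfies $d(M\#N) = d(M)\,d(N)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:props} (2)]
By Corollary \ref{cor:relation} we have $d(N)=1$, so $d(M\#N) = d(M)$. Also $b^+(M\#N) = b^+(M)+b^+(N)$. The formula now follows from Proposition \ref{prop:char} and the identity $(1-\xi)^2 = 2(1-\xi)$.
\end{proof}

The summands $M$ that we use are built from the following example.

\begin{theorem}[Kang-Park-Taniguchi \cite{kpt}]\label{thm:kpt}
The standard $4$-sphere has a smooth involution $\iota_{CS}$, with fixed point set a $2$-sphere, for which the admissible triple of Example \ref{ex:spin} has Real degree $3$.
\end{theorem}

The involution is the deck transformation of the double cover of $S^4$ branched along a Cappell-Shaneson $2$-knot. The degree is computed in \cite{kpt}, and the cover is diffeomorphic to $S^4$ by work of Akbulut \cite{akb} and Gompf \cite{gom}.

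\begin{corollary}\label{cor:glued}
Let $N$ be an admissible triple with an invariant metric of positive scalar curvature and $b^+(N)=b$. Let $X$ be the equivariant connected sum of $N$ with $2^m$ copies of $(S^4,\iota_{CS})$, where $m \ge 0$. Then
\[
SW^K(X) = (1-\xi)^b + 2^{m+b+2}\,e\,(1-\xi)
\]
for an odd integer $e$. Hence $2^{m+b+2}e(1-\xi)=0$ in $K_{\Z_2}(B)$ for every compact $B$ with an equivariant map to $\Rp(X)$.
\end{corollary}
\begin{proof}
Let $M$ be the sum of the $2^m$ copies. Then $d(M) = 3^{2^m}$ by Theorems \ref{thm:mult} and \ref{thm:kpt}. By induction on $m$, we have $3^{2^{m+1}}-1 = 2^{m+3}e$ with $e$ odd. So $SW^K(M) = 1+2^{m+2}e(1-\xi)$ by Proposition \ref{prop:char}. Now apply parts (2) and (1) of Theorem \ref{thm:props}.
\end{proof}

\section{Involutions of the $4$-ball}\label{sec:ball}

Corollary \ref{cor:glued} restricts the equivariant maps to $\Rp(X)$. In this section we prove a result in the opposite direction: summing with $2^m$ copies of an involution of $S^4$ does not change the associated bundle over $\RP^m$. This is a geometric form of the fact that the cohomology of $\Z_2$ in positive degrees is annihilated by $2$.

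Let $L = \operatorname{diag}(1,1,-1,-1)$ act on $\R^4$. Let $\mathcal{D}$ be the group of diffeomorphisms of $\R^4$ which are the identity outside the open unit ball, with the $\mathcal{C}^\infty$ topology. A \emph{ball involution} is a smooth involution $\theta$ of $\R^4$ with $\theta L \in \mathcal{D}$. It extends to $S^4 = \R^4 \cup \{\infty\}$. Conversely, an involution of $S^4$ with a fixed surface is linear near a point of that surface. So by the disc theorem it is conjugate, by an orientation preserving diffeomorphism, to the extension of a ball involution.

\begin{definition}
A \emph{trivialisation of $\theta$ over $S^m$} is a continuous map $h : S^m \to \mathcal{D}$ such that $h(-t) = \theta \, h(t) L$ for all $t$.
\end{definition}

The map $f \mapsto \theta f L$ is an involution of $\mathcal{D}$, and a trivialisation is an equivariant map from the antipodal sphere. We will repeatedly use the following observation:
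\begin{itemize}
\item[$(*)$]{An equivariant map from $S^j$ which is null-homotopic as an ordinary map extends to an equivariant map from $S^{j+1}$.}
\end{itemize}
Indeed, the null-homotopy defines it on one hemisphere and equivariance defines it on the other.

Put $p_1 = -p_2 = (\tfrac12,0,0,0)$ and $p_3 = -p_4 = (0,0,\tfrac12,0)$, and define $e_i(x) = p_i + x/10$. For $f \in \mathcal{D}$ write $f^{(i)} = e_i f e_i^{-1} \in \mathcal{D}$. Diffeomorphisms with different superscripts have disjoint supports, so they commute. We also have
\begin{equation}\label{equ:conj}
L f^{(1)} L = (LfL)^{(1)}, \qquad L f^{(2)} L = (LfL)^{(2)}, \qquad L f^{(3)} L = (LfL)^{(4)}.
\end{equation}
For a ball involution $\theta$, define
\[
\theta\natural\theta = (\theta L)^{(1)} (\theta L)^{(2)} L.
\]
This is a ball involution, and its extension to $S^4$ is an equivariant connected sum of two copies of that of $\theta$.

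\begin{lemma}\label{lem:double}
If $\theta$ has a trivialisation over $S^m$, then $\theta \natural \theta$ has a trivialisation over $S^{m+1}$.
\end{lemma}
\begin{proof}
Let $h$ be a trivialisation of $\theta$ over $S^m$ and set
\[
h'(t) = h(t)^{(1)} \; h(t)^{(2)} \; \bigl(h(t)^{-1}\bigr)^{(3)} \; \bigl(L\,h(-t)^{-1}L\bigr)^{(4)}.
\]
By \eqref{equ:conj},
\[
(\theta\natural\theta)\, h'(t) L = \bigl(\theta h(t)L\bigr)^{(1)} \bigl(\theta h(t)L\bigr)^{(2)} \bigl(L\,h(t)^{-1}L\bigr)^{(4)} \bigl(h(-t)^{-1}\bigr)^{(3)} = h'(-t).
\]
So $h'$ is a trivialisation of $\theta\natural\theta$ over $S^m$.

Each map $f \mapsto f^{(i)}$ is homotopic to the identity of $\mathcal{D}$, through conjugation by the maps $x \mapsto \lambda p_i + (1-\tfrac{9}{10}\lambda)x$ for $\lambda\in[0,1]$. Since $L\,h(-t)L = L\theta\, h(t)$, it follows that $h'$ is homotopic to
\[
t \mapsto h(t) \, h(t) \, h(t)^{-1} \bigl(L\theta\,h(t)\bigr)^{-1} = (L\theta)^{-1},
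\]
which is constant. Now apply $(*)$.
\end{proof}

Let $\theta_0$ be a ball involution representing $\iota_{CS}$, and define $\theta_{m+1} = \theta_m\natural\theta_m$. Every ball involution $\theta$ has a trivialisation over $S^0$, namely $h(1)=\mathrm{id}$ and $h(-1) = \theta L$. By induction we obtain:

\begin{corollary}\label{cor:triv}
The involution $\theta_m$ has a trivialisation over $S^m$.
\end{corollary}

\section{Applications of the gluing formula}\label{sec:appl}

\subsection{General setup}\label{sec:setup}

Let $(X,\iota,\s)$ be an admissible triple with an invariant metric $g_0$ of positive scalar curvature, and put $b = b^+(X)$. Choose an oriented chart $\R^4 \to X$, centred on a fixed surface, in which $\iota = L$. We regard $\mathcal{D}$ as a group of diffeomorphisms of $X$ by means of this chart. Let $\iota_m$ be the involution of $X$ which equals $\theta_m$ in the chart and $\iota$ elsewhere. Then $(X,\iota_m)$ is an equivariant connected sum of $(X,\iota)$ with $2^m$ copies of $(S^4,\iota_{CS})$. So Corollary \ref{cor:glued} applies to the action of $\iota_m$ on $\Rp(X)$.

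Every manifold in Theorem \ref{thm:main} carries such a triple and metric. To see this, take equivariant connected sums of the triples in Examples \ref{ex:spin} and \ref{ex:cp2}. The Gromov-Lawson construction of a metric of positive scalar curvature on a connected sum can be performed equivariantly at fixed points \cite{grla,bb}.

\subsection{Homology and homotopy groups of spaces of metrics}

\begin{theorem}\label{thm:general}
In the setting of \textsection\ref{sec:setup}, let $\mathcal{C} \subseteq \Rp(X)$ be a subspace which contains $g_0$ and is preserved by all diffeomorphisms of $X$. Let $\mathcal{C}_0$ be the path component of $g_0$ in $\mathcal{C}$. Then for every $m \ge 1$:
\begin{itemize}
\item[(1)]{$H_j(\mathcal{C}_0,\Z_2) \neq 0$ for some $j$ with $m \le j < 2^{m+b+3}$.}
\item[(2)]{$\pi_j(\mathcal{C}_0) \neq 0$ for some $j$ with $m \le j \le 2m+2b+5$.}
\end{itemize}
\end{theorem}

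\begin{proof}
Let $\Z_2$ act on $\mathcal{C}$ by $\iota_m$. By Corollary \ref{cor:triv} there is a map $h : S^m \to \mathcal{D}$ such that $h(-t) = \iota_m h(t) \iota$ as diffeomorphisms of $X$. Define
\[
\gamma : S^m \to \mathcal{C}, \qquad \gamma(t) = h(t)_* g_0.
\]
Since $\iota$ preserves $g_0$, we have $\gamma(-t) = (\iota_m)_*\gamma(t)$, so $\gamma$ is equivariant. As $S^m$ is connected, the image of $\gamma$ lies in one path component $\mathcal{C}_1$, and this component is preserved by $\iota_m$. Any of the diffeomorphisms $h(t)$ gives a homeomorphism from $\mathcal{C}_0$ to $\mathcal{C}_1$. So it suffices to prove (1) and (2) for $\mathcal{C}_1$.

(1) Let $Y = \mathcal{C}_1 \times_{\Z_2} S^\infty$ and let $u \in H^1(Y,\Z_2)$ be the class of the double cover. The map $t \mapsto [\gamma(t),t]$ descends to a map $\RP^m \to Y$, under which $u$ pulls back to the generator. Hence $u^m \neq 0$.

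We claim that $u^{n}=0$ for $n = 2^{m+b+3}$. A cohomology class with coefficients in a field is zero if its pullback to every finite complex is zero. So let $P \to Y$ be a map from a finite complex and let $B \to P$ be the induced double cover. Then $B$ maps equivariantly to $\Rp(X)$, and $K_{\Z_2}(B) = K(P)$. By Corollary \ref{cor:glued}, the bundle $\xi^{\oplus ne/2}$ on $P$ is stably trivial for some odd $e$. The mod $2$ reduction of $c_1(\xi)$ is $u^2$. Taking total Chern classes mod $2$, we get
\[
1 = (1+u^2)^{ne/2} = (1+u^{n})^{e}.
\]
The term of degree $n$ shows that $u^n=0$ on $P$, which proves the claim.

Let $j$ be the largest integer with $u^j \neq 0$. Then $m \le j<n$. The Gysin sequence of the double cover contains the exact piece
\[
H^j(\mathcal{C}_1,\Z_2) \longrightarrow H^j(Y,\Z_2) \stackrel{u}{\longrightarrow} H^{j+1}(Y,\Z_2).
\]
The non-zero class $u^j$ lies in the kernel of the second map. Hence $H^j(\mathcal{C}_1,\Z_2) \neq 0$, and so $H_j(\mathcal{C}_1,\Z_2) \neq 0$.

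(2) Put $n' = 2m+2b+6$ and suppose that $\pi_j(\mathcal{C}_1)=0$ for $m \le j<n'$. By repeated use of $(*)$, the map $\gamma$ extends to an equivariant map $S^{n'} \to \mathcal{C}_1$. Corollary \ref{cor:glued} then gives $2^{m+b+2}e(1-\xi)=0$ in $K(\RP^{n'})$, with $e$ odd. But $1-\xi$ has order $2^{n'/2} = 2^{m+b+3}$ in this group \cite[Theorem 7.3]{ada}. This is a contradiction.
\end{proof}

Theorem \ref{thm:main} is the case $\mathcal{C} = \Rp(X)$. Corollary \ref{cor:curv} follows by taking $\mathcal{C}$ to be the space of metrics of positive sectional or positive Ricci curvature, and $g_0$ to be the Fubini-Study metric or the product of round metrics.

\subsection{Exotic bundles}

\begin{proof}[Proof of Theorem \ref{thm:bundles}]
Put $n = 2b+6$. Recall that $\iota_0$ is the sum of $\iota$ with a single copy of $\iota_{CS}$. Consider the smooth bundles
\[
E = S^n \times_{\Z_2} (X,\iota), \qquad E' = S^n \times_{\Z_2} (X,\iota_0)
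\]
over $\RP^n$. The invariant metric $g_0$ gives a fibrewise metric of positive scalar curvature on $E$. Such a metric on $E'$ would be a map $S^n \to \Rp(X)$, equivariant for $\iota_0$. This is excluded by Corollary \ref{cor:glued} with $m=0$, because $1-\xi$ has order $2^{b+3}$ in $K(\RP^n)$.

The group of homeomorphisms of $\R^4$ which are the identity outside the open unit ball is contractible, by the Alexander trick. So by $(*)$ there is a map $h$ from $S^n$ to this group with $h(-t) = \theta_0 h(t)L$. The map $(t,x) \mapsto (t,h(t)x)$ descends to an isomorphism of topological bundles $E \to E'$.
\end{proof}

\begin{remark}
The method does not reach the manifolds $\#^p\CP^2\#^p\CPb$ with $p \ge 1$. For an admissible triple, $c_1(\s)$ lies in the $(-1)$-eigenspace of $\iota$, which is negative definite by condition (iii). If $\sigma(X)=0$, then condition (ii) forces $c_1(\s)$ to be torsion, so a simply-connected $X$ must be spin. In particular, we do not know whether $\Rp(\CP^2\#\CPb)$ is contractible.
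\end{remark}

\end{document}
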